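\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Gravity water waves over a flat bottom in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for three dimensional gravity water waves of finite depth with initial data that is small in $H^N\cap\dot H^{-1/2}$. No spatial weights are used, and the norm at low frequencies is critical for the KP-II limit. In particular, long waves in the Boussinesq regime, and long waves with small profile in the KP regime, exist for all time.
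\end{abstract}

\maketitle

\section{Introduction}

Let $\{(x,z)\in\R^2\times\R:-1<z<h(t,x)\}$ denote the region filled by an incompressible, irrotational, inviscid fluid moving under gravity, with no surface tension. The depth and the gravitational constant are normalized to one. If $\psi$ is the trace of the velocity potential on the free surface, then
\begin{equation}\label{ww}
\partial_th=G(h)\psi,\qquad
\partial_t\psi=-h-\frac12|\nabla\psi|^2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{equation}
Here $G(h)\psi=(\partial_z\Phi-\nabla h\cdot\nabla\Phi)|_{z=h}$, where $\Phi$ is harmonic in the fluid, $\Phi=\psi$ on the surface, and $\partial_z\Phi=0$ on the bottom (see \cite{L}). Linearizing at the rest state gives
\[
(\partial_t+i\Lambda)(h+i\Lambda\psi)=0,\qquad \Lambda=G_0^{1/2},\qquad G_0=|D|\tanh|D|.
\]

Most work on the stability of the rest state concerns the fluid of infinite depth, for which $\Lambda=|D|^{1/2}$. The known results may be summarized as follows.

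\begin{theorem}[Small data global existence]\label{known}
In infinite depth, small smooth initial data gives a global solution. The same is true for \eqref{ww} if the data is also small in a norm with spatial weights.
\end{theorem}

In infinite depth, this was proved for localized data by Germain, Masmoudi and Shatah \cite{GMS} and by Wu \cite{Wu}. Zheng \cite{Z} reduced the weight to an arbitrarily small power of $|x|$, and proved almost global existence without weights. Recently Ifrim, Pineau and Tataru \cite{IPT} removed the weights altogether, at low regularity. The finite depth statement is due to Wang \cite{W}. To our knowledge, no global result without localization is available in finite depth.\medskip

The obstacle is the behavior of long waves. In infinite depth the normal form that removes the quadratic terms is harmless at low frequencies. The problem is then effectively cubic, and so belongs to the circle of the global well--posedness conjecture in \cite{IT}. In finite depth $\Lambda(\xi)=|\xi|-|\xi|^3/6+\cdots$. Three nearly parallel waves of frequency $k\ll1$ are coupled with strength $k$ and miss resonance by only $k^3$. As a result, waves of the form
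\begin{equation}\label{kp}
h=k^2h_*(k^3t,k(x_1-t),k^2x_2)
\end{equation}
are governed by the KP-II equation, which is quadratic \cite{ASL}. The $H^N$ norm of \eqref{kp} is $O(k^{1/2})$ however large $h_*$ is, so smallness in $H^N$ does not make the flow nearly linear. The Sobolev norm that measures the size of $h_*$ is $\dot H^{-1/2}$. As $k\to0$ it becomes the critical norm in which Hadac, Herr and Koch \cite{HHK} proved small data scattering for KP-II. We prove the corresponding theorem for the full system \eqref{ww}. As usual, it is stated in terms of Alinhac's good unknown.

\begin{definition}
The letters $\lambda,\mu,\nu$ denote dyadic numbers. Let $f_\lambda=P_\lambda f$ be the Littlewood--Paley projection, with radial symbol $\varphi(\xi/\lambda)$ supported in $\lambda/2\le|\xi|\le2\lambda$. For a symbol $p(x,\xi)$ let
\[
T_pf=\sum_{\lambda\ge1}(P_{\le2^{-10}\lambda}\,p)(x,D)f_\lambda .
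\]
Let $(V,B)=(\nabla\Phi,\partial_z\Phi)|_{z=h}$ be the velocity on the surface, and define
\[
\omega=\psi-T_Bh,\qquad u=h+i\Lambda\omega .
\]
\end{definition}

\begin{theorem}\label{main}
There exists $N_0$ such that for every $N\ge N_0$ there is $\epsilon_*>0$ with the following property. If $(h_0,\nabla\psi_0)\in H^N\times H^{N-1}$ and
\begin{equation}\label{small}
\|u_0\|_{H^N\cap\dot H^{-1/2}}\le\epsilon\le\epsilon_*,
\end{equation}
then \eqref{ww} has a unique global solution with $u\in C(\R;H^N)$, and
\[
\sup_{t\in\R}\|u(t)\|_{H^N\cap\dot H^{-1/2}}+\|u\|_{L^4(\R\times\R^2)}\lesssim\epsilon .
\]
Moreover, $e^{it\Lambda}u(t)$ converges in $H^N\cap\dot H^{-1/2}$ as $t\to\pm\infty$.
\end{theorem}

\begin{remark}\label{rem}
Since $T_Bh$ has no frequencies below $1/4$, \eqref{small} holds if $(h_0,\nabla\psi_0)$ is small in $H^{N+1/2}\cap\dot H^{-1/2}$. This space is translation invariant and contains all Schwartz functions, with no condition on the mean. We do not compute $N_0$, and we make no claim about data that is small only in $H^N$.
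\end{remark}

Because the low frequency norm is critical, the theorem applies uniformly in the long wave limit.

\begin{corollary}\label{long}
Let $h_*\in H^{N+1}$, $\psi_*\in H^{N+2}$ and $0<k\le1$. The solution of \eqref{ww} is global and scatters in each of the following cases.

\textup{(a)} $h_0=\alpha h_*(kx)$ and $\psi_0=\alpha k^{-1}\psi_*(kx)$, where $h_*\in\dot H^{-1/2}$ and $\alpha k^{-3/2}$ is small depending on the profiles. This includes the Boussinesq regime $\alpha=k^2$, for profiles of any size, once $k$ is small.

\textup{(b)} $h_0=k^2h_*(kx_1,k^2x_2)$ and $\psi_0=k\psi_*(kx_1,k^2x_2)$, where $\||D_1|^{-1/2}h_*\|_{L^2}+\||D_1|^{1/2}\psi_*\|_{L^2}$ is small depending only on $N$, and $k$ is small depending on the profiles.
\end{corollary}

In the Boussinesq and KP regimes, Alvarez-Samaniego and Lannes \cite{ASL} proved existence up to times of order $k^{-3}$, with no smallness assumption on the profiles. See also \cite{FM} for recent work on large time existence.

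\subsection{Outline of argument}
We follow the strategy that Dodson and Marzuola \cite{DM} use for Schr\"odinger maps. The endpoint Strichartz norm $L^2_tL^\infty_x$ is not available in two space dimensions. In its place one proves $L^2_{t,x}$ bounds for the product of a low and a high frequency piece of the solution, by differentiating an interaction Morawetz potential. The forcing term enters only through its product with the solution in $L^1_{t,x}$, and this product is controlled by the same bilinear bounds. Interaction Morawetz estimates originate in \cite{CKSTT}. Their use for bilinear estimates is due to Planchon and Vega \cite{PV}, and in quasilinear problems to Ifrim and Tataru \cite{IT}. We use this method for the short waves, and the method of \cite{HHK} for the long waves.

Throughout, $C$ in an exponent denotes a constant \emph{independent of $N$}, and $N_0$ is large compared with all such constants. Implicit constants may depend on $N$. The constant $c>0$ is small and may decrease from line to line.

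Let $u$ be a small solution on $[0,T]$, extended to $\R$ as a solution of the linear equation outside $[0,T]$. Its dispersion is measured at lower regularity by
\[
\|u\|_Z^2=\sum_\lambda\lambda^{-1}\jp\lambda^{N}\|u_\lambda\|_{U^2}^2,
\]
where $U^2$ is the atomic space adapted to $e^{-it\Lambda}$. For $\lambda$ at least a fixed constant $\lambda_0$, we will construct a correction $w_\lambda$ of $u_\lambda$ that solves
\begin{equation}\label{weq}
\partial_tw_\lambda+Lw_\lambda=f_\lambda .
\end{equation}
Here $L$ is skew--adjoint, and $f_\lambda$ is at least cubic and loses no derivatives. Set
\[
E_\lambda=\|w_\lambda(0)\|_{L^2}^2+\|w_\lambda f_\lambda\|_{L^1([0,T]\times\R^2)},
\]
and make the bootstrap assumption
\begin{equation}\label{boot}
\|u\|_{L^\infty_tH^N}+\|u\|_Z+\Big(\sum_{\lambda\ge\lambda_0}\lambda^{2N}E_\lambda\Big)^{1/2}\le\epsilon_1:=\epsilon^{2/3}.
\end{equation}
It is improved by three lemmas, in which \eqref{small} and \eqref{boot} are assumed.

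\begin{lemma}[Dispersive bound]\label{lZ}
We have $\|u\|_Z\lesssim\epsilon+\epsilon_1^2$.
\end{lemma}

\begin{lemma}[Bilinear estimate]\label{lbil}
There is a sequence with $\sum c_\lambda^2\le1$ such that for $\jp\mu\le c\lambda$ and $y\in\R^2$,
\[
\|u_\mu(\cdot+y)w_\lambda\|_{L^2([0,T]\times\R^2)}+\|u_\mu(\cdot+y)u_\lambda\|_{L^2([0,T]\times\R^2)}
\lesssim\epsilon_1^2\mu^{1/3}\jp\mu^{C-N/2}\lambda^{-N}c_\lambda .
\]
\end{lemma}

\begin{lemma}[Change in energy]\label{lE}
We have $\|u\|_{L^\infty_tH^N}^2+\sum\lambda^{2N}E_\lambda\lesssim\epsilon^2+\epsilon_1^4$.
\end{lemma}

Section \ref{s2} contains the linear estimates and the interaction Morawetz argument. In Section \ref{s3} we study $G(h)$. We allow complex $h$ there, so that Taylor remainders are controlled by Cauchy's estimate. Equation \eqref{weq} is derived in Section \ref{s4}. The three lemmas are proved in Section \ref{s5}, and Theorem \ref{main} and Corollary \ref{long} in Section \ref{s6}.

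\section{A warmup: bilinear estimates for linear equations}\label{s2}

\subsection{Free waves}
The function $\Lambda(\rho)$ is the geometric mean of $\rho$ and $\tanh\rho$, so $\Lambda''<0$ on $(0,\infty)$. Together with the expansions at $0$ and $\infty$, this gives
\begin{equation}\label{conc}
\Lambda'(\rho)\sim\jp\rho^{-1/2},\qquad-\Lambda''(\rho)\sim\rho\jp\rho^{-5/2}.
\end{equation}
Suppose $\xi_1+\xi_2+\xi_3=0$, with $\nu\sim|\xi_1|\le|\xi_2|\le|\xi_3|\sim\mu$. Then for any signs,
\begin{equation}\label{res}
\aligned
|\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)|&\ge\Lambda(\xi_1)+\Lambda(\xi_2)-\Lambda(|\xi_1|+|\xi_2|)\\
&=\int_0^{|\xi_1|}\!\!\int_0^{|\xi_2|}|\Lambda''(s+s')|\,ds\,ds'\gtrsim\nu\mu^2\jp\mu^{-5/2}.
\endaligned
\end{equation}

Let $U^p,V^p$ be the spaces of \cite[Section 2]{HHK} adapted to $e^{-it\Lambda}$. We allow nonzero limits at $-\infty$, so that they contain the free waves. A $U^p$ atom is a function $\sum_n1_{I_n}(t)e^{-it\Lambda}\phi_n$, with disjoint intervals $I_n$ and $\sum\|\phi_n\|_{L^2}^p=1$. The space $V^p$ consists of the $v$ for which $e^{it\Lambda}v$ has bounded $p$-variation in $L^2$. Let $Q_{<d}$ be the smooth projection to $|\tau+\Lambda(\xi)|\lesssim d$, and let $Q_{\ge d}=1-Q_{<d}$. We use the following facts from \cite{HHK}.
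\begin{itemize}
\item $U^2\subset V^2\subset U^q\subset L^\infty_tL^2_x$ for $q>2$.
\item If $f\in L^1_tL^2_x$ is supported in $[0,T]$, then the $U^2$ norm of its Duhamel integral is $\lesssim\sup|\int f\bar v\,dx\,dt|$. The supremum is over $v$ supported in $[0,T]$ with $\|v\|_{V^2}\le1$.
\item $Q_{<d}$ is uniformly bounded on $V^2$ and $L^\infty_tL^2_x$, and $\|Q_{\ge d}v\|_{L^2_{t,x}}\lesssim d^{-1/2}\|v\|_{V^2}$.
\item An operator of norm at most $K$ on $U^4$ and $K'\le K$ on $U^2$ has norm $\lesssim K'(1+\log(K/K'))$ on $V^2$.
\end{itemize}

\begin{lemma}\label{lin}
If $2<q\le\infty$, $\frac1q+\frac1p=\frac12$ and $\nu\le\mu$, then
\begin{align}
\|v_\lambda\|_{L^q_tL^p_x}&\lesssim\jp\lambda\|v_\lambda\|_{V^2},\label{str}\\
\|v_\nu v'_\mu\|_{L^2_{t,x}}&\lesssim(\nu/\mu)^{1/3}\jp\mu^2\|v_\nu\|_{V^2}\|v'_\mu\|_{V^2}.\label{bil}
\end{align}
\end{lemma}

\begin{proof}
The kernel of $e^{-it\Lambda}P_\lambda$ is $O(\lambda^2/|t\Lambda(\lambda)|)$ by the trivial bound or by nonstationary phase, unless $|t|\Lambda(\lambda)\ge1$ and $|x|\sim|t|\Lambda'(\lambda)$. In that case write it as a multiple of $\int e^{-it\Lambda(\rho)}J_0(\rho|x|)\varphi(\rho/\lambda)\rho\,d\rho$. The asymptotics of $J_0$ and van der Corput's lemma give the bound $\lambda(\lambda|x|)^{-1/2}|t\Lambda''(\lambda)|^{-1/2}$. By \eqref{conc} the kernel is always $O(|t|^{-1}\jp\lambda^{3/2})$. The $TT^*$ argument and $V^2\subset U^q$ give \eqref{str}.

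By \eqref{str} with $q=4$, we may assume $\nu\le\mu/16$ in \eqref{bil}. For free waves of norm one, Plancherel's theorem and the Cauchy--Schwarz inequality bound the square of the left side by
\[
\sup_{\tau,\xi}\int_{|\eta|\sim\nu,\ |\xi-\eta|\sim\mu}\delta(\tau-\Lambda(\eta)-\Lambda(\xi-\eta))\,d\eta .
\]
Let $\theta$ be the angle between $\eta$ and $\xi$. The angle between $\eta$ and $\xi-\eta$ is at least $\theta$. Hence the derivative of $\Lambda(\eta)+\Lambda(\xi-\eta)$ with respect to $|\eta|$ is at least
\[
\Lambda'(|\eta|)-\Lambda'(|\xi-\eta|)\cos\theta\gtrsim\jp\mu^{-5/2}(\mu^2+\theta^2).
\]
The integral is therefore $\lesssim\nu\jp\mu^{5/2}\int(\mu^2+\theta^2)^{-1}d\theta\lesssim\jp\mu^{5/2}\nu/\mu$. Thus the product has norm $\lesssim(\nu/\mu)^{1/2}\jp\mu^2$ on $U^2\times U^2$, and $\lesssim\jp\mu^2$ on $U^4\times U^4$. Passing to $V^2$ costs two factors of $\log(\mu/\nu)$.
\end{proof}

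\subsection{The interaction Morawetz estimate}
We now let the high frequency factor solve a forced equation with variable coefficients. Short gravity waves are slow, and the next theorem uses nothing else about them.

\begin{theorem}\label{mor}
Let $\lambda\ge1$, and let $A(t)\ge0$ be bounded with $\|A\|_{L^3}\le1$. Let $L(t)$ be skew--adjoint on $L^2(\R^2)$, with kernel
\begin{equation}\label{ker}
|L(t;x,y)|\lesssim(\lambda^{1/2}+\lambda A(t))\,\lambda^2\jp{\lambda(x-y)}^{-6}.
\end{equation}
Suppose $\partial_tw+Lw=f\in L^1_tL^2_x$ on $[0,T]$, and let $E=\|w(0)\|_{L^2}^2+\|wf\|_{L^1_{t,x}}$. Then $\|w\|^2_{L^\infty_tL^2_x}\le2E$, and for $\jp\mu\le c\lambda$,
\[
\|v_\mu w\|_{L^2([0,T]\times\R^2)}^2\lesssim\jp\mu^4\|v_\mu\|_{U^2}^2E .
\]
\end{theorem}

\begin{proof}
The first claim follows from skew--adjointness. For the second, the atomic structure of $U^2$ allows us to take $v=v_\mu$ to be a free wave of norm one. After a finite angular decomposition and a rotation, $\hat v$ is supported in the convex set $\{\xi_1\ge\mu/4,\ |\xi|\le2\mu\}$, where $\partial_1\Lambda\sim\jp\mu^{-1/2}$. Put
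\[
\rho(t,x_1)=\int|v|^2dx_2,\qquad k_\mu(x_1)=\mu\jp{\mu x_1}^{-2},\qquad\tilde\rho=k_\mu*\rho .
\]
By the frequency localization of $v$ and the form of $k_\mu$,
\begin{equation}\label{rho}
|v(x)|^2\lesssim\mu\tilde\rho(x_1),\qquad\tilde\rho\le\mu,\qquad k_\mu*\tilde\rho\lesssim\tilde\rho,\qquad\tilde\rho(x_1)\lesssim\jp{\mu(x_1-y_1)}^2\tilde\rho(y_1).
\end{equation}

The function $\rho$ is an integral of $\hat v(t,\xi)\overline{\hat v(t,\eta)}e^{i(\xi_1-\eta_1)x_1}$ over $\xi_2=\eta_2$. Let $n$ be the real function obtained by inserting in this integral the factor
\[
\frac{\xi_1-\eta_1}{\Lambda(\xi)-\Lambda(\eta)}=\Big(\int_0^1\partial_1\Lambda(\eta+s(\xi-\eta))\,ds\Big)^{-1}.
\]
Then $\partial_tn+\partial_1\rho=0$. The inserted factor has size $\jp\mu^{1/2}$ and is smooth at scale $\mu$. After a cutoff, its kernel for each $\xi_2$ is $O(\jp\mu^{1/2}k_\mu\otimes k_\mu)$. By the Cauchy--Schwarz inequality, $|n|\lesssim\jp\mu^{1/2}\tilde\rho$. Therefore $\Theta(t,x_1)=\int_{-\infty}^{x_1}k_\mu*n$ satisfies
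\[
\partial_t\Theta=-\tilde\rho,\qquad|\partial_1\Theta|\lesssim\jp\mu^{1/2}\tilde\rho,\qquad|\Theta|\lesssim\jp\mu^{1/2}.
\]

Our interaction Morawetz potential is $M(t)=\int\Theta|w|^2dx$. With $I(t)=\int\tilde\rho|w|^2dx$,
\[
\frac{d}{dt}M=-I-([\Theta,L]w,w)_{L^2}+2\operatorname{Re}\int\Theta\,\bar wf\,dx .
\]
By \eqref{rho},
\[
|\Theta(x_1)-\Theta(y_1)|\lesssim\jp\mu^{1/2}|x-y|\jp{\mu(x-y)}^2\tilde\rho(x_1)^{1/2}\tilde\rho(y_1)^{1/2}.
\]
By \eqref{ker} and Schur's test, the commutator term is $O(\jp\mu^{1/2}(\lambda^{-1/2}+A)I)$. Since $\jp\mu\le c\lambda$, Young's inequality bounds it by $\frac12I+O(\jp\mu^{3/2}A^3I)$. Also $I\le2\mu E$. Integrating in time,
\[
\int_0^TI\,dt\lesssim\jp\mu^{1/2}E+\mu\jp\mu^{3/2}\|A\|_{L^3}^3E .
\]
The first bound in \eqref{rho} completes the proof.
\end{proof}

\section{The Dirichlet--Neumann Operator}\label{s3}

\subsection{Tame maps}
Define
\[
\|f\|_{X^\rho}=\|P_{\le1}f\|_{L^6}+\sum_{\lambda>1}\lambda^\rho\|f_\lambda\|_{L^6},\qquad\text{and fix}\quad r=5N/9 .
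\]
For $\rho\ge1$, $X^\rho$ is an algebra contained in $W^{\rho-1,\infty}$, and $H^{N-2}\subset X^r$. In Sections \ref{s3} and \ref{s4}, $h$ and $\omega$ are complex valued, and $u$ stands for the pair $u^\pm=h\pm i\Lambda\omega$. An expression such as $|\nabla h|^2$ means $\nabla h\cdot\nabla h$. Physical states are those with $u^-=\overline{u^+}$.

\begin{definition}
Let $F$ be a holomorphic function of $u$ with $F(0)=0$. We call $F$ a \emph{coefficient} if there is an absolute constant $m$ such that, for each $\rho\ge m+1$, $F$ maps a ball around $0$ in $X^\rho$ boundedly into $X^{\rho-m}$. We call $F$ \emph{tame of order $m$} if there is $\delta>0$ such that
\[
\|F(u)\|_{H^{s-m}}\lesssim\|u\|_{H^s}\qquad\text{for}\quad\|u\|_{X^r}<\delta,\quad s\in\{N-1,N\}.
\]
A sequence $(F_\lambda)$ is tame of order $0$ if this holds with $(\sum\lambda^{2s}\|F_\lambda(u)\|_{L^2}^2)^{1/2}$ on the left.
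\end{definition}

Write $F^{(n)}$ for the term of degree $n$ in the Taylor series of $F$, and $F^{\ge n}$ for the sum of the terms of degree at least $n$. If $F$ is tame of order $m$, apply Cauchy's estimate to $\vartheta\mapsto F(\vartheta u)$ on the disc $|\vartheta|<\delta/\|u\|_{X^r}$. This gives
\begin{equation}\label{cauchy}
\|F^{\ge n}(u)\|_{H^{N-m}}\lesssim\|u\|_{X^r}^{n-1}\|u\|_{H^N},\qquad\|u\|_{X^r}\le\delta/2 .
\end{equation}

We use the standard paradifferential calculus \cite{M,ABZ}. A symbol has order $m$ if $\|\partial_\xi^\beta p(\cdot,\xi)\|_{W^{1,\infty}}\lesssim|\xi|^{m-|\beta|}$ for $|\xi|\ge1/2$. If $p,p'$ have orders $m,m'$, then the operators
\[
T_p,\qquad T_pT_{p'}-T_{pp'},\qquad(T_{\bar p})^*-T_p
\]
have orders $m$, $m+m'-1$ and $m-1$ on Sobolev spaces. The operator $T_p$ also maps $X^{\rho+m}$ to $X^\rho$, by the kernel bounds for its dyadic pieces. For $f,g\in W^{2,\infty}$ the operator $T_fT_g-T_{fg}$ has order $-2$, and $\|fg-T_fg-T_gf\|_{H^{s+2}}\lesssim\|f\|_{W^{2,\infty}}\|g\|_{H^s}$ for $s\ge0$. Notice that $T_p\omega$ depends only on $P_{\ge1/4}\omega$, which lies in $H^{s+1/2}$ when $u\in H^s$.

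\subsection{Elliptic bounds}

\begin{lemma}\label{ell}
The functions $\nabla\psi$, $B$, $V$ and $G(h)\psi$ are coefficients and are tame of order $1$. Moreover, $G(h)\psi=-\dv\mathbf j$, where $\mathbf j$ is tame of order $1$. The time derivative of a coefficient, computed from \eqref{ww}, is a coefficient.
\end{lemma}

\begin{proof}
For $-1\le z\le0$ let
\[
\tilde h=(1+z)h,\qquad\zeta=\nabla\tilde h,\qquad J=1+h,\qquad\phi(x,z)=\Phi(x,z+\tilde h).
\]
The vertical and horizontal velocities are $b=\partial_z\phi/J$ and $\mathbf v=\nabla\phi-b\zeta$. Laplace's equation becomes
\[
\dv(J\mathbf v)+\partial_z(b-\zeta\cdot\mathbf v)=0,\qquad(b-\zeta\cdot\mathbf v)|_{z=-1}=0,\qquad\phi|_{z=0}=\psi .
\]
Hence $G(h)\psi=B-V\cdot\nabla h=-\dv\mathbf j$, where $\mathbf j=\int_{-1}^0J\mathbf v\,dz$.

Write $g=\nabla_{x,z}\phi$ and $(J\mathbf v,b-\zeta\cdot\mathbf v)=g+\mathbb Mg$. The matrix $\mathbb M$ is an analytic function of $(h,\zeta)$ that vanishes at the origin. The weak form of the problem is
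\begin{equation}\label{neu}
g=g_0-\mathcal S(\mathbb Mg),\qquad g_0=\nabla_{x,z}\frac{\cosh((1+z)|D|)}{\cosh|D|}\psi ,
\end{equation}
where $\mathcal S$ is the orthogonal projection in $L^2_{x,z}$ onto gradients of functions vanishing at $z=0$. The Green's function of $|\xi|^2-\partial_z^2$ for these boundary conditions is
\[
\frac{\cosh(|\xi|(1+\min(z,z')))\,\sinh(-|\xi|\max(z,z'))}{|\xi|\cosh|\xi|}.
\]
Therefore $\mathcal Sf=(0,0,f_3)+\int K(z,z',D)f(z')\,dz'$, where $K$ is smooth in $\xi\in\R^2$ and
\[
|\partial_\xi^\beta K|\lesssim\jp\xi^{1-|\beta|}e^{-|z-z'||\xi|/2}.
\]

Let $\tilde X^\rho$ and $\tilde H^s$ be the spaces obtained from $X^\rho$ and $H^s$ by measuring each dyadic piece in $C_zL^6_x$ and $C_zL^2_x$ respectively. The usual product and paradifferential estimates hold in these spaces, and the bound on $K$ shows that $\mathcal S$ is bounded on them. So for $\rho\ge1$, $s>1$, and $h$ small in $X^{\rho+1}$, the Neumann series for \eqref{neu} converges, is holomorphic in $h$, and gives
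\begin{equation}\label{g}
\|g\|_{\tilde X^\rho}\lesssim\|\nabla\psi\|_{X^\rho},\qquad\|g\|_{\tilde H^{s-1}}\lesssim\|\nabla\psi\|_{H^{s-1}}+\|\nabla\psi\|_{X^1}\|h\|_{H^s}.
\end{equation}

Next, $\nabla\psi=\nabla\omega+\nabla T_Bh$, where $B$ is linear in $\nabla\psi$. We have $\|\nabla T_Bh\|_{X^\rho}\lesssim\|B\|_{L^\infty}\|h\|_{X^{\rho+1}}$ and $\|\nabla T_Bh\|_{H^{s-1}}\lesssim\|B\|_{L^\infty}\|h\|_{H^s}$. A second Neumann series shows that $\nabla\psi$ is a coefficient and is tame of order $1$. By \eqref{g}, so are $B$, $V$, $G(h)\psi$ and $\mathbf j$.

It follows that $\partial_th$ and $\partial_t\psi$ are coefficients. By Cauchy's estimate, the differential of a bounded holomorphic map is bounded on a smaller ball. The chain rule in the variables $(h,\nabla\psi)$ then shows that $\partial_tB$ is a coefficient. Hence so is $\partial_tu$, and the chain rule in the variable $u$ gives the last claim.
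\end{proof}

\subsection{Paralinearization}
For real $h$ and $\psi$, formulas of the following type are due to Alazard and M\'etivier \cite{AM} and Alazard, Burq and Zuily \cite{ABZ}. We repeat their argument because we need it on a complex ball. Define
\[
\kappa=\sqrt{(1+|\nabla h|^2)|\xi|^2-(\nabla h\cdot\xi)^2},\qquad\ell=\kappa\tanh((1+h)|\xi|),\qquad a=1+\partial_tB+V\cdot\nabla B .
\]
The symbol $\ell-\kappa$ has order $-\infty$. The factor $\tanh((1+h)|\xi|)$ is included in order to obtain the cancellation \eqref{null} below.

\begin{proposition}\label{para}
The expression $\partial_th+T_V\cdot\nabla h-T_\ell\omega$ is tame of order $0$. The expression $\partial_t\omega+T_V\cdot\nabla\omega+T_ah$ is tame of order $-1$.
\end{proposition}

\begin{proof}
We say that an identity holds modulo a space if the error is $O(\|u\|_{H^s})$ in that space. Let $\varpi=\phi-T_b\tilde h$, so that $\varpi|_{z=0}=\omega$. By \eqref{g}, $b$ and $\nabla\varpi$ are bounded in $\tilde H^{s-1}$. In nondivergence form, Laplace's equation is
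\[
\partial_zb=\frac J{1+|\zeta|^2}\big(2\zeta\cdot\nabla b-\Delta\phi+b\Delta\tilde h\big).
\]
In particular $\partial_zb\in L^\infty$. Modulo $\tilde H^{s-1}$, the expression in parentheses equals $2T_\zeta\cdot\nabla b-\Delta\varpi$. Set
\[
\fa_\pm=\frac{i\zeta\cdot\xi\pm\sqrt{(1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2}}{1+|\zeta|^2}.
\]
Then
\[
\partial_zb=T_{J(\fa_++\fa_-)}b-T_{J\fa_+\fa_-}\varpi\quad\text{mod }\tilde H^{s-1},\qquad\partial_z\varpi=T_Jb\quad\text{mod }\tilde H^s .
\]
Thus $\theta=(1+z)(b-T_{\fa_+}\varpi)\in\tilde H^{s-1}$ vanishes at $z=-1$ and solves
\[
(\partial_z+|D|)\theta=T_{J\fa_-+|\xi|}\theta+f,\qquad\|f\|_{\tilde H^{s-1}}\lesssim\|u\|_{H^s}.
\]
The symbol on the right has order $1$ and size $O(\delta)$. By Duhamel's formula, for $\lambda\ge4$,
\[
\|\theta_\lambda\|_{C_zL^2}\lesssim\delta\sum_{\lambda'\sim\lambda}\|\theta_{\lambda'}\|_{C_zL^2}+\lambda^{-1}\|f_\lambda\|_{C_zL^2}.
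\]
Multiply by $\lambda^{s-1}\min(\lambda,n)$, take the $\ell^2$ norm, absorb the first term, and let $n\to\infty$. This gives $\|\theta\|_{\tilde H^s}\lesssim\|u\|_{H^s}$, so $B=T_{\fa_+}\omega$ modulo $H^s$.

Since $V=\nabla\psi-B\nabla h$,
\begin{equation}\label{V}
V+T_{\nabla h}B=\nabla\omega+T_{\nabla B}h\quad\text{mod }H^{s+1}.
\end{equation}
Therefore, modulo $H^s$,
\[
\partial_th+T_V\cdot\nabla h=B-T_{\nabla h}\cdot V=T_{1+|\nabla h|^2}B-T_{i\nabla h\cdot\xi}\,\omega=T_\kappa\omega=T_\ell\omega .
\]

The second equation in \eqref{ww} reads $\partial_t\psi+h=\frac12B^2-\frac12|V|^2-BV\cdot\nabla h$. Paralinearize the right side and subtract $T_B\partial_th=T_B(B-V\cdot\nabla h)$. Using \eqref{V} we obtain, modulo $H^{s+1}$,
\[
\partial_t\psi+h-T_B\partial_th=-T_V\cdot V-T_{V\cdot\nabla h}B=-T_V\cdot\nabla\omega-T_{V\cdot\nabla B}h .
\]
The left side is $\partial_t\omega+h+T_{\partial_tB}h$, which proves the second claim.
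\end{proof}

\section{The Paralinearized Water Wave Equation}\label{s4}

\subsection{Symmetrization}\label{sym}
Let $\gamma=\sqrt{a\ell}-\Lambda$ and $\sigma^\pm=V\cdot\xi\pm\gamma$. Define
\[
W^\pm=u^\pm+T_{\sqrt a-1}h\pm iT_{\sqrt\ell-\Lambda}\omega,\qquad\cN^\pm=(\partial_t\pm i\Lambda)W^\pm .
\]
Both $W$ and $\cN$ are coefficients, and $W-u$ is tame of order $0$ and at least quadratic. Up to the low frequency term $(1-T_1)u^\pm$, we have $W^\pm=T_{\sqrt a}h\pm iT_{\sqrt\ell}\omega$. The symbols $\partial_t\sqrt a$ and $\partial_t\sqrt\ell$ have orders $0$ and $1/2$ by Lemma \ref{ell}. So by Proposition \ref{para}, modulo terms that are tame of order $0$,
\[
(\partial_t+T_V\cdot\nabla)W^\pm=T_{\ell\sqrt a}\,\omega\mp iT_{a\sqrt\ell}\,h=\mp iT_{\sqrt{a\ell}}W^\pm .
\]
In other words,
\begin{equation}\label{W}
\cN^\pm=-iT_{\sigma^\pm}W^\pm+R^\pm,\qquad R^\pm\text{ tame of order }0 .
\end{equation}

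Local well--posedness for \eqref{ww} is classical \cite{L,ABZ}, and the version we need follows from \eqref{W}. Indeed, $u\mapsto W$ is holomorphic and tangent to the identity, so it is bi-Lipschitz near $0$ in both $H^{N-1}$ and $H^N$. The maps $R^\pm$ are Lipschitz in both spaces. The symbols $\sigma^\pm$ are real for physical states, and are Lipschitz functions of $u\in H^{N-1}$. Thus \eqref{W} is a symmetric hyperbolic equation. The usual energy method, with bounds in $H^N$ and difference bounds in $H^{N-1}$, gives a unique solution $u\in C([-1,1];H^N)$ for small physical data.

\subsection{Bounds on the quadratic and cubic terms}
The first terms in the Taylor series of $G(h)$ are (see \cite{CSS,L})
\[
G(h)=G_0-(\dv h\nabla+G_0hG_0)+\big(\tfrac12G_0h^2\Delta+\tfrac12\Delta h^2G_0+G_0hG_0hG_0\big)+\cdots .
\]
Let $F=(\partial_t+i\Lambda)u^+=(G(h)\psi-G_0\omega)+i\Lambda(\partial_t\omega+h)$. Then $F^{(1)}=0$ and
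\begin{equation}\label{F2}
\aligned
F^{(2)}={}&-\dv(h\nabla\omega)-G_0(hG_0\omega-T_{G_0\omega}h)\\
&+i\Lambda\big(\tfrac12(G_0\omega)^2-\tfrac12|\nabla\omega|^2-T_{G_0\omega}G_0\omega+T_{G_0h}h\big).
\endaligned
\end{equation}
By Lemma \ref{ell} and Proposition \ref{para}, $F=\dv F'+\Lambda F''$ with $F',F''$ tame of order $1$. So by \eqref{cauchy},
\begin{equation}\label{Fn}
\|P_\lambda F^{\ge n}\|_{L^2}\lesssim\lambda\jp\lambda^{1-N}\|u\|_{X^r}^{n-1}\|u\|_{H^N}.
\end{equation}

For $n=2,3$ we regard terms of degree $n$ as symmetric $n$-linear Fourier multipliers. A \emph{block} is a set $\{\mu_i/2\le|\xi_i|\le2\mu_i,\ 1\le i\le n\}$. The \emph{norm} of a symbol on a block is the infimum of the total variations of the measures on $\R^{2n}$ whose Fourier transform equals the symbol there. This norm is submultiplicative. The multiplier applied to $u_{\mu_1},\dots,u_{\mu_n}$ is an integral of products of translates of these functions against such a measure. A symbol is \emph{moderate} if its norm on each block is $\lesssim\jp{\max\mu_i}^C$.

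Let $\chi(\eta,\xi)$ be the frequency cutoff in the definition of $T_p$. For nonempty $S$ let $\xi_S=\sum_{i\in S}\xi_i$. Call a symbol \emph{elementary} if it is a fixed finite linear combination of products of the following factors:
\begin{enumerate}
\item[(i)] $\Lambda(\xi_S)$, components of $\xi_S$, and components of $\xi_i/\Lambda(\xi_i)$;
\item[(ii)] $\chi(\xi_S,\xi_{S'})e(\xi_{S'})$, where $e(\xi)$ is a monomial in $\xi$, $|\xi|^{\pm1/2}$ and $(\tanh|\xi|)^{\pm1/2}$;
\item[(iii)] $\varphi(\xi_S/\lambda)$, where $\lambda$ is a dyadic parameter.
\end{enumerate}
A dyadic decomposition in $\xi_S$ or $\xi_{S'}$ shows that each factor is moderate. Hence elementary symbols are moderate, uniformly in $\lambda$.

To third order, $F$, $W$, $\cN$ and $R^\pm$ are obtained from $h$ and $\omega$ by finitely many products, derivatives, paradifferential operators and applications of $\Lambda$. The function $\omega$ always appears under $\nabla$, $\Lambda$ or some $T_p$. So their quadratic and cubic symbols are elementary. Every term of $F^{(2)}$ and $F^{(3)}$ begins with $\dv$ or $\Lambda$, and $W-u$ has no frequencies below $1/4$. Hence
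\begin{equation}\label{gain}
\nu^{-1}P_\nu F^{(2)},\quad\nu^{-1}P_\nu F^{(3)},\quad\nu^{-1}P_\nu\cN^{(2)},\quad\nu^{-1}P_\nu W^{(2)}\quad\text{are moderate, uniformly in }\nu .
\end{equation}
None of these symbols depends on $N$, and so neither do the exponents $C$.

The next lemma converts $L^2$ bounds into kernel bounds, so that we never have to compute the cubic terms.

\begin{lemma}\label{soft}
Let $n\in\{2,3\}$. Suppose $(H_\lambda)_{\lambda\ge\lambda_0}$ is tame of order $0$ and $H^{(n)}_\lambda$ is elementary. Write the frequencies as $(\eta,\xi)$, with $\eta\in\R^{2(n-1)}$. Then in the region $|\xi|\sim\lambda$, $|\eta|\le c\lambda$, the symbol of $H_\lambda^{(n)}$ is a finite sum of terms
\begin{equation}\label{form}
p(\eta)\,g(\lambda^{-1/2},\eta/\lambda,\xi/\lambda).
\end{equation}
Here $p$ is elementary, $g$ is smooth up to the value $0$ of its first argument, and neither depends on $\lambda$.
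\end{lemma}

\begin{proof}
Put $\tau=\lambda^{-1/2}$. In this region a cutoff $\chi$ that involves $\xi$ is identically $0$ or $1$. A factor (iii) that does not involve $\xi$ vanishes. The function $\tanh(|\xi'|/\tau^2)$ is smooth on $\{\tau\ge0,\ |\xi'|\sim1\}$. Hence the symbol is a finite sum of terms \eqref{form} multiplied by integer powers of $\tau$. Expand each $g$ by Taylor's formula in $(\tau,\eta/\lambda)=(\tau,\tau^2\eta)$. Up to terms \eqref{form}, the symbol becomes $\sum_{j=1}^{j_0}\tau^{-j}m_j(\eta,\xi/\lambda)$, with $m_j$ independent of $\lambda$.

Fix $|\xi_0|\sim1$ and $f_1,\dots,f_n$ with $\hat f_i\in C_0^\infty(\R^2\setminus0;\mathbb C^2)$. The functions $f_1,\dots,f_{n-1}$ and $\lambda^{-N}e^{i\lambda\xi_0\cdot x}f_n$ are bounded in $H^N$. By \eqref{cauchy} and polarization,
\[
\|H^{(n)}_\lambda(f_1,\dots,f_{n-1},e^{i\lambda\xi_0\cdot x}f_n)\|_{L^2}\lesssim1 .
\]
Multiply by $\tau^{j_0}e^{-i\lambda\xi_0\cdot x}$ and let $\lambda\to\infty$. It follows that the multiplier $m_{j_0}(\eta,\xi_0)$ annihilates $(f_1,\dots,f_n)$. Thus $m_{j_0}=0$, and by induction all the $m_j$ vanish.
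\end{proof}

Say that a bilinear symbol $q$ has \emph{low--high order} $m$ if, in the same region,
\[
|\partial_\eta^\alpha\partial_\xi^\beta q(\eta,\xi)|\lesssim_{\alpha,\beta}|\eta|^{-|\alpha|}\jp\eta^C\lambda^{m-|\beta|}.
\]
Its norm on a block $|\eta|\sim\mu$, $|\xi|\sim\lambda$ is then $\lesssim\jp\mu^C\lambda^m$. We use the same term for trilinear symbols that satisfy these bounds in each of $\eta_1,\eta_2$.

When $n=2$, the factor $p$ in \eqref{form} is a polynomial in $\eta$, $\Lambda(\eta)$ and $\eta/\Lambda(\eta)$. So \eqref{form} has low--high order $0$, and it is smooth in polar coordinates for $\eta$, up to $|\eta|=0$. In particular, $W^{(2)}$ and $(R^\pm)^{(2)}$ have low--high order $0$.

\subsection{The normal form}
Normal forms were introduced to dispersive equations by Shatah \cite{S}. The paradifferential version used here is in the spirit of Alazard and Delort \cite{AD}. Define
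\[
\Op(\sigma)=\tfrac12\big(T_{\sigma^+}+(T_{\overline{\sigma^+}})^*\big),\qquad L=i\Lambda+i\Op(\sigma).
\]
The operator $L$ is holomorphic in $u$, and it is skew--adjoint for physical states. For $\lambda\ge\lambda_0$, \eqref{W} gives
\[
R_\lambda:=(\partial_t+L)P_\lambda W^+=P_\lambda R^++i\big(\Op(\sigma)P_\lambda-P_\lambda T_{\sigma^+}\big)W^+ .
\]
The last operator is bounded on $L^2$ and acts only on frequencies $\sim\lambda$, so $(R_\lambda)$ is tame of order $0$. It has no linear term, its quadratic and cubic terms are elementary, and it has frequencies in $[\lambda/4,4\lambda]$. Write $R^{(2)}_\lambda=\cQ_\lambda(u,u)$, with symmetric symbol $q_\lambda$. Lemma \ref{soft} applies to $q_\lambda$. We claim that moreover
\begin{equation}\label{null}
q_\lambda(\eta,\xi)/|\eta|\quad\text{has low--high order }0 .
\end{equation}

By smoothness in polar coordinates, it suffices to check that $q_\lambda\to0$ as $\eta\to0$ along a ray. In this limit the low frequency input acts as a constant elevation $h^0$ and a constant velocity $V^0$. Its contributions to $G_0\omega$, $G_0h$ and $\nabla h$ vanish, as do the time derivatives of $h^0$ and $V^0$. Let $p=h^0(|\xi|^2-G_0(\xi)^2)/(2\Lambda(\xi))$, which is the linear part of $\sqrt\ell-\Lambda$. Using \eqref{F2}, the three contributions to $q_\lambda$ act on the high frequency input as $\varphi(\xi/\lambda)$ times
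\[
F^{(2)}\to2p\Lambda\omega-iV^0\cdot\xi\,u^+,\qquad(\partial_t+i\Lambda)(ip\omega)\to-iph-p\Lambda\omega,\qquad i(V^0\cdot\xi+p)u^+ .
\]
Their sum is zero, which proves \eqref{null}.\medskip

Let $\cB_\lambda$ be the symmetric bilinear operator whose symbol on the components $(u^{\iota_1},u^{\iota_2})$ is
\[
\beta_\lambda=iq_\lambda/\Omega,\qquad\Omega=\Lambda(\xi_1+\xi_2)-\iota_1\Lambda(\xi_1)-\iota_2\Lambda(\xi_2).
\]
Consider first $(\xi_1,\xi_2)=(\eta,\xi)$ with $|\eta|\le c\lambda$. For $\lambda_0$ large, $|\Lambda(\xi+\eta)-\Lambda(\xi)|\lesssim|\eta|\lambda^{-1/2}\ll\Lambda(\eta)$. So $|\Omega|\sim\Lambda(\eta)$ if $\iota_2=+$, and $|\Omega|\sim\lambda^{1/2}$ if $\iota_2=-$, with matching bounds on derivatives. Recording only the sign $\iota_2$, we obtain from \eqref{null} that
\begin{equation}\label{beta}
\beta_\lambda^+\text{ has low--high order }0,\qquad\beta_\lambda^-\text{ has low--high order }-\tfrac12 .
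\end{equation}
If both inputs have frequency $\gtrsim\lambda$, then all three frequencies are $\gtrsim1$. By \eqref{res}, $1/\Omega$ is then smooth with polynomial bounds. Thus $\beta_\lambda$ is moderate, uniformly in $\lambda$.

Now define
\[
w_\lambda=P_\lambda W^++\cB_\lambda(W,W).
\]
Since $i\Omega\beta_\lambda=-q_\lambda$, equation \eqref{weq} holds with
\begin{equation}\label{f}
f_\lambda=R_\lambda-\cQ_\lambda(W,W)+2\cB_\lambda(W,\cN)+i\Op(\sigma)\cB_\lambda(W,W).
\end{equation}

\begin{proposition}\label{nf}
The sequences $(w_\lambda-u^+_\lambda)$ and $(f_\lambda)$ are tame of order $0$. The first is at least quadratic, and the second is at least cubic. The symbol of $f^{(3)}_\lambda$ is moderate, uniformly in $\lambda$. On a block with $\jp{\mu_1},\jp{\mu_2}\le c\lambda$, its norm is $\lesssim\jp{\mu_1}^C\jp{\mu_2}^C$.
\end{proposition}

\begin{proof}
The orders of vanishing follow from the construction. Split each input of $\cQ_\lambda$ and $\cB_\lambda$ into frequencies below and above $c\lambda$. The inputs cannot both be low. If both are high, their frequencies are comparable, and moderation gives
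\[
\|\cB_\lambda(P_{>c\lambda}f,P_{>c\lambda}g)\|_{L^2}\lesssim\lambda^{-s-2}\|f\|_{X^C}\|g\|_{H^{s-1}} .
\]
The same holds for $\cQ_\lambda$. This is enough for all such terms in $w_\lambda$ and \eqref{f}.

If the first input $f$ is low, then $\cB_\lambda(P_{\le c\lambda}f,g)=\sum_\pm T_{p^\pm}g^\pm$, because $\chi=1$ on the support of the symbol. The symbols $p^\pm$ are supported in $|\xi|\sim\lambda$. By \eqref{beta} they have orders $0$ and $-1/2$, and size
\[
\lesssim\sum_\mu\jp\mu^C\|f_\mu\|_{L^\infty}\lesssim\|f\|_{X^{C+1}} .
\]
The same holds for $\cQ_\lambda$, with order $0$. Since $W$ and $\cN$ are coefficients, this handles $w_\lambda$, $\cQ_\lambda(W,W)$, and the part of $\cB_\lambda(W,\cN)$ in which $\cN$ is low. Now take $f=W$. By \eqref{W}, what remains of \eqref{f} is, up to terms of order $0$,
\[
2i\sum_\pm\big(T_{\sigma^+}T_{p^\pm}-T_{p^\pm}T_{\sigma^\pm}\big)W^\pm=2i\sum_\pm[T_{\sigma^+},T_{p^\pm}]W^\pm+4iT_{p^-}T_\gamma W^- .
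\]
These operators have order $0$, since $\gamma$ has order $1/2$. They act only on frequencies $\sim\lambda$, so $(f_\lambda)$ is tame of order $0$.

The cubic term is
\[
f_\lambda^{(3)}=R_\lambda^{(3)}-2\cQ_\lambda(u,W^{(2)})+2\cB_\lambda(u,\cN^{(2)})+i\Op(\sigma^{(1)})\cB_\lambda(u,u).
\]
In the middle two terms, decompose the output of $W^{(2)}$ and $\cN^{(2)}$ dyadically. The sum over low frequencies converges by \eqref{gain}, so $f_\lambda^{(3)}$ is moderate.

Finally, let the inputs be $\eta_1,\eta_2,\xi$, with $\jp{\eta_i}\lesssim c\lambda$. Then $|\xi|\sim\lambda$, and Lemma \ref{soft} gives the required bound for $R_\lambda^{(3)}$. If $W^{(2)}$ or $\cN^{(2)}$ acts on the two low inputs, use the same dyadic sum together with \eqref{null} and \eqref{beta}. In the remaining terms, the symbol is a product of two low--high symbols. Let $s^\pm(\eta,\xi)$ be the symbol of the linear part of $\sigma^\pm$. Then $s^+$ has order $1$, $s^+-s^-$ has order $1/2$, and $\Op(\sigma^{(1)})$ has symbol $\frac12(s^+(\eta,\xi)+s^+(\eta,\xi+\eta))$. By \eqref{W}, up to symbols of low--high order $0$, we are left with
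\[
2i\big(s^+(\eta_2,\xi+\eta_1)\beta^\pm_\lambda(\eta_1,\xi)-\beta^\pm_\lambda(\eta_1,\xi+\eta_2)s^\pm(\eta_2,\xi)\big).
\]
By the mean value theorem and \eqref{beta}, this also has low--high order $0$.
\end{proof}

\section{Three dimensional water wave flow}\label{s5}

We return to a physical solution $u=u^+$ satisfying \eqref{boot}. By \eqref{boot} and \eqref{str},
\[
\|u_\lambda\|_{L^{5/2}_tL^{10}_x}\lesssim\epsilon_1\lambda^{1/2}\jp\lambda^{1-N/2},\qquad\|u_\lambda\|_{L^\infty_tL^2_x}\lesssim\epsilon_1\lambda^{1/2}\jp\lambda^{-N}.
\]
Interpolate, with weights $5/6$ and $5/8$ on the first bound. Since $r<7N/12$, for $N$ large we get
\begin{equation}\label{S}
\|u_\lambda\|_{L^3_tL^6_x}+\|u_\lambda\|_{L^4_{t,x}}\lesssim\epsilon_1\lambda^{1/2}\jp\lambda^{-r-1}.
\end{equation}
The same argument applies to $Q_{<d}u_\lambda$. The gap $r-N/2=N/18$ will absorb all derivative losses in Lemma \ref{lZ}. With $A(t)=\|u(t)\|_{X^r}$, we also have
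\begin{equation}\label{A}
\|A\|_{L^3\cap L^\infty}\lesssim\epsilon_1 .
\end{equation}

\subsection{Dispersive bound: Proof of Lemma \ref{lZ}}
The extended solution satisfies $(\partial_t+i\Lambda)u=1_{[0,T]}F$, and the free evolution of $u_0$ contributes $O(\epsilon)$ to the $Z$ norm. By \eqref{gain}, \eqref{Fn}, \eqref{S} and \eqref{A},
\[
\|P_\lambda F^{\ge3}\|_{L^1_tL^2_x([0,T]\times\R^2)}\lesssim\epsilon_1^3\lambda\jp\lambda^{C-r}.
\]
So $F^{\ge3}$ contributes $O(\epsilon_1^3)$.

Before turning to $F^{(2)}$, we improve the modulation bound at high frequencies. The same estimates give $\|P_\lambda F\|_{L^2([0,T]\times\R^2)}\lesssim\epsilon_1^2\lambda^{C-r}$ for $\lambda\gtrsim1$. Hence $\|Q_{\ge d}u_\lambda\|_{L^2_{t,x}}\lesssim\epsilon_1d^{-1}\lambda^{C-r}$. Taking the geometric mean with the $V^2$ bound,
\begin{equation}\label{mod}
\|Q_{\ge d}u_\lambda\|_{L^2_{t,x}}\lesssim\epsilon_1d^{-3/4}\lambda^{C-N/2-N/36},\qquad\lambda\gtrsim1 .
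\end{equation}

Each term of \eqref{F2} has the form $m_0(D)(m_1(D)u^\pm\cdot m_2(D)u^\pm)$, where $|m_0|\lesssim|\xi|\jp\xi^C$ and $|m_1|,|m_2|\lesssim\jp\xi^C$. For a paraproduct, this holds after splitting into three terms, once the dyadic frequency of the high input is fixed. Bounded multipliers preserve all the bounds on $u_\lambda$ above. We suppress them, as well as complex conjugates. By duality it suffices to prove
\begin{equation}\label{tri}
\sum_{\lambda_1,\lambda_2,\lambda_3}\jp{\max\lambda_i}^C\Big|\int u_{\lambda_1}u_{\lambda_2}v_{\lambda_3}\,dx\,dt\Big|\lesssim\epsilon_1^2
\quad\text{when}\quad\sum_\lambda\lambda^{-1}\jp\lambda^{-N}\|v_\lambda\|_{V^2}^2\le1 .
\end{equation}
Here $v_\lambda$ has frequency $\sim\lambda$ and is supported in $[0,T]$.

Let $f_\nu$ be the factor with the lowest frequency. The other two factors $g,g'$ have frequency $\sim\mu=\max\lambda_i$. Put $d=c\nu\mu^2\jp\mu^{-5/2}$. By \eqref{res}, the integral vanishes when $Q_{<d}$ is applied to all three factors. Therefore, with all norms taken in $L^2_{t,x}$,
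\begin{equation}\label{three}
\Big|\int f_\nu gg'\Big|\le\|Q_{\ge d}f_\nu\|\,\|\tilde P_\nu(gg')\|+\|Q_{\ge d}g\|\,\|Q_{<d}f_\nu\cdot g'\|+\|Q_{\ge d}g'\|\,\|Q_{<d}f_\nu\cdot Q_{<d}g\|,
\end{equation}
where $\tilde P_\nu$ is a slightly wider projection. We sum first in $\nu$, with $g$ and $g'$ fixed. For the first term we use the Cauchy--Schwarz inequality and
\begin{equation}\label{orth}
\sum_\nu\|\tilde P_\nu(gg')\|_{L^2_{t,x}}^2\lesssim\|g\|_{L^4_{t,x}}^2\|g'\|_{L^4_{t,x}}^2 .
\end{equation}

\emph{Case $\mu\le1$.} Here $d^{-1/2}\sim\nu^{-1/2}\mu^{-1}$. Use \eqref{orth} and \eqref{str} for the first term of \eqref{three}, and \eqref{bil} for the other two. This gives
\[
\sum_{\nu\le\mu}\Big|\int f_\nu gg'\Big|\lesssim\Big(\sum_{\nu\le1}\nu^{-1}\|f_\nu\|_{V^2}^2\Big)^{1/2}\mu^{-1}\|g\|_{V^2}\|g'\|_{V^2}.
\]
By the Cauchy--Schwarz inequality, the sum over $\mu\le1$ is $O(\epsilon_1^2)$.

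\emph{Case $\mu>1$.} Here $d\sim\nu\mu^{-1/2}$. At least one of $g,g'$ is a piece of $u$, and we call it $g$. Whether $v$ supplies $f_\nu$ or $g'$, we have
\[
\|f_\nu\|_{V^2}\|g'\|_{V^2}\lesssim\epsilon_1a_\nu\nu^{1/2}\mu^{N/2+1},\qquad\sum_\nu a_\nu^2\le1 .
\]
By \eqref{orth} and \eqref{S}, the first term of \eqref{three} sums over $\nu$ to $O(\epsilon_1^2\mu^{C-N/18})$. By \eqref{mod} and \eqref{bil}, the second term is
\[
\lesssim\epsilon_1^2\nu^{-3/4+1/3+1/2}\mu^{C-N/36}=\epsilon_1^2\nu^{1/12}\mu^{C-N/36}.
\]
For the third term, the geometric mean of \eqref{bil} and the $L^4\times L^4$ bound is
\[
\|Q_{<d}f_\nu\cdot Q_{<d}g\|_{L^2_{t,x}}\lesssim\epsilon_1\nu^{1/6}\mu^{C-N/2-N/36}\|f_\nu\|_{V^2}.
\]
So the third term is $O(\epsilon_1^2\nu^{1/6}\mu^{C-N/36})$. For $N$ large, these bounds are summable over $\nu\le\mu$ and $\mu>1$. This proves \eqref{tri} and Lemma \ref{lZ}.\qed

\subsection{Bilinear estimate: Proof of Lemma \ref{lbil}}
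Since $w_\lambda$ has frequency $\sim\lambda$, we may replace $L$ in \eqref{weq} by $\tilde P_\lambda L\tilde P_\lambda$, where $\tilde P_\lambda=1$ on $\lambda/8\le|\xi|\le8\lambda$. This operator is skew--adjoint. It satisfies \eqref{ker}, because $\sigma^+$ has order $1$ and size $O(A(t))$. Theorem \ref{mor} gives
\begin{equation}\label{bw}
\|w_\lambda\|_{L^\infty_tL^2_x}^2\le2E_\lambda,\qquad\|u_\mu(\cdot+y)w_\lambda\|_{L^2_{t,x}}\lesssim\epsilon_1\mu^{1/2}\jp\mu^{2-N/2}E_\lambda^{1/2}.
\end{equation}
To pass from $w_\lambda$ to $u_\lambda$, let $e_\lambda(t)=\lambda^N\|u_\lambda-w_\lambda\|_{L^2_x}$. By Proposition \ref{nf} and \eqref{cauchy},
\begin{equation}\label{diff}
\sum_{\lambda\ge\lambda_0}e_\lambda(t)^2\lesssim\epsilon_1^2A(t)^2 .
\end{equation}
By Bernstein's inequality, $\|u_\mu(t)\|_{L^\infty}\lesssim\mu^{1/3}\jp\mu^{-r}A(t)$. Hence
\[
\|u_\mu(\cdot+y)(u_\lambda-w_\lambda)\|_{L^2_{t,x}}\lesssim\mu^{1/3}\jp\mu^{-r}\lambda^{-N}\|Ae_\lambda\|_{L^2_t}.
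\]
By \eqref{diff} and \eqref{A}, $\sum_\lambda\|Ae_\lambda\|_{L^2_t}^2\lesssim\epsilon_1^6$. The lemma follows, with $c_\lambda$ a multiple of $\epsilon_1^{-1}\lambda^NE_\lambda^{1/2}+\epsilon_1^{-2}\|Ae_\lambda\|_{L^2_t}$.\qed

\subsection{Change in energy: Proof of Lemma \ref{lE}}
By Proposition \ref{nf}, $\sum\lambda^{2N}\|w_\lambda(0)\|_{L^2}^2\lesssim\epsilon^2$ and $f_\lambda=f_\lambda^{(3)}+f_\lambda^{\ge4}$. By \eqref{cauchy}, \eqref{bw} and \eqref{A},
\[
\sum_\lambda\lambda^{2N}\|w_\lambda f_\lambda^{\ge4}\|_{L^1_{t,x}}\lesssim\epsilon_1^2\int_0^TA^3dt\lesssim\epsilon_1^5 .
\]

Decompose $f_\lambda^{(3)}$ into blocks with $\mu_1\le\mu_2\le\mu_3$. If $\jp{\mu_2}>c\lambda$, then $\jp{\mu_2}\sim\mu_3\gtrsim\lambda$. By moderation and the $L^3_tL^6_x$ bound in \eqref{S}, the sum of these blocks has $L^1_tL^2_x$ norm $\lesssim\epsilon_1^3\lambda^{C-2r}$. Since $2r=10N/9$, they contribute $O(\epsilon_1^4)$ to $\sum\lambda^{2N}E_\lambda$.

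If $\jp{\mu_2}\le c\lambda$, then $\mu_3\sim\lambda$. By Proposition \ref{nf} and Lemma \ref{lbil}, the block contributes to $\|w_\lambda f_\lambda\|_{L^1_{t,x}}$ at most a constant times
\[
\aligned
\jp{\mu_1}^C\jp{\mu_2}^C\sup_y\|u_{\mu_1}(\cdot+y)w_\lambda\|_{L^2_{t,x}}\sup_y\|u_{\mu_2}(\cdot+y)u_{\mu_3}\|_{L^2_{t,x}}\qquad\\
\lesssim\epsilon_1^4\lambda^{-2N}c_\lambda c_{\mu_3}\prod_{i=1}^2\mu_i^{1/3}\jp{\mu_i}^{C-N/2}.
\endaligned
\]
Summing, we conclude that $\sum\lambda^{2N}E_\lambda\lesssim\epsilon^2+\epsilon_1^4$. The $H^N$ bound follows from \eqref{bw} and \eqref{diff} for frequencies $\lambda\ge\lambda_0$, and from Lemma \ref{lZ} for $\lambda<\lambda_0$.\qed

\section{Proof of Theorem 2}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal it suffices to consider $t\ge0$. Section \ref{sym} provides a unique local solution, which continues as long as its $H^N$ norm stays small. At $T=0$ the left side of \eqref{boot} is $O(\epsilon)$. It is continuous in $T$. Indeed, \eqref{Fn} with $n=2$ shows that the $Z$ norm is Lipschitz in $T$, and $\sum\lambda^{2N}\|w_\lambda f_\lambda\|_{L^1_x}$ is bounded by Proposition \ref{nf}.

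Under \eqref{boot}, Lemmas \ref{lZ} and \ref{lE} bound the left side of \eqref{boot} by $O(\epsilon+\epsilon_1^2)=O(\epsilon)$. This is less than $\epsilon_1/2$ when $\epsilon_*$ is small. By continuity the solution is global, and \eqref{boot} holds for every $T$ with $\epsilon_1$ replaced by $O(\epsilon)$. Together with \eqref{str}, this gives the stated bounds.

For each $\lambda$, the function $e^{it\Lambda}u_\lambda(t)$ has bounded $2$-variation on $[0,\infty)$, so it converges in $L^2$. The $Z$ bound makes the low frequency tail small in $\dot H^{-1/2}$, uniformly in $t$. It remains to control the high frequency tail. Since $\partial_tu$ is bounded in $H^{N-2}\subset X^r$, the function $A\in L^3$ is Lipschitz, and so $A(t)\to0$. By \eqref{bw} and \eqref{diff}, with $E_\lambda$ computed on $[0,\infty)$,
\[
\limsup_{t\to\infty}\sum_{\lambda\ge\lambda_1}\lambda^{2N}\|u_\lambda(t)\|_{L^2}^2\lesssim\sum_{\lambda\ge\lambda_1}\lambda^{2N}E_\lambda .
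\]
The right side tends to zero as $\lambda_1\to\infty$. Therefore $e^{it\Lambda}u(t)$ converges in $H^N\cap\dot H^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{long}]
In case (a), scaling gives $\|(h_0,\nabla\psi_0)\|_{H^{N+1}\cap\dot H^{-1/2}}\lesssim\alpha k^{-3/2}$, with a constant depending on the profiles. In case (b), the $H^{N+1}$ norm is $O(k^{1/2})$. With $\xi^k=(\xi_1,k\xi_2)$,
\[
\|(h_0,\nabla\psi_0)\|_{\dot H^{-1/2}}^2\sim\int\big(|\xi^k|^{-1}|\hat h_*|^2+|\xi^k||\hat\psi_*|^2\big)\,d\xi .
\]
As $k\to0$, the integral converges to a multiple of $\||D_1|^{-1/2}h_*\|_{L^2}^2+\||D_1|^{1/2}\psi_*\|_{L^2}^2$. In both cases Remark \ref{rem} shows that Theorem \ref{main} applies.
\end{proof}

\end{document}
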